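\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
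\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\AGM}{\operatorname{AGM}}

\begin{document}

\begin{abstract}
Under iteration of a mapping class of a surface, ranks of Floer cohomology grow at a rate which is an algebraic integer. We prove that in simply connected Stein domains of high dimension, a product of four Dehn twists can have transcendental growth rate; that the ranks for a product of thirteen twists can encode any computation in linear space; and that algebraicity of the growth rate is undecidable. The same holds for products of spherical twists on smooth projective varieties, so the algebraicity question for categorical entropy has a negative answer. The geometric input is that every directed algebra over $\bQ$ is the directed Floer algebra of a collection of Lagrangian spheres.
\end{abstract}

\title{Transcendence and undecidability in the dynamics of Dehn twists}
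\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Results}

Let $M$ be a Stein domain with $c_1(M)=0$, and let $\phi$ be a compactly supported symplectomorphism. Its \emph{growth rate} is
\[
\lambda(\phi)=\sup_{L,L'}\ \limsup_{k\to\infty}\ \big(\dim HF^*(L,\phi^kL')\big)^{1/k},
\]
where $L,L'$ run over closed exact Lagrangian branes, and Floer cohomology has complex coefficients. The logarithm of $\lambda(\phi)$ is the Floer-theoretic entropy of the symplectic mapping class of $\phi$. We write $\tau_i$ for the Dehn twist in a Lagrangian sphere $V_i$, and $\AGM$ for the arithmetic-geometric mean.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, there is a simply connected Stein domain of complex dimension $n$, containing Lagrangian spheres $V_1,\dots,V_4$, such that the growth rate of $\phi=\tau_4^{-1}\tau_3^{-1}\tau_1\tau_2$ is transcendental. Explicitly, $\lambda=\lambda(\phi)\approx 18.409$ is determined by
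\[
\AGM(\eta+4,\eta-4)=2,\qquad \eta=\lambda^{1/2}-\lambda^{-1/2}>4.
\]
\end{theorem}

With more twists, the ranks themselves are essentially unconstrained. A set $\cS$ of positive integers is \emph{decidable in linear space} if a deterministic Turing machine decides whether $k\in\cS$ using $O(k)$ cells. The primes, the squares and the powers of two are examples.

\begin{theorem}\label{thm:universal}
Let $\cS$ be decidable in linear space, and put $f_\cS(t)=\sum_{k\in\cS}t^k$. For all sufficiently large $n$, there is a simply connected Stein domain of complex dimension $n$, containing Lagrangian spheres $V_1,\dots,V_{14}$, such that $\phi=\tau_{13}^{-1}\tau_1\cdots\tau_{12}$ satisfies
\[
\sum_{k\geq 0}\dim HF^*(\phi^kV_{13},V_{14})\,t^k=\frac{1}{a(t)-b(t)f_\cS(t)}
\]
for some $a,b\in\bQ(t)$ with $b\neq0$. This series has radius of convergence $1/\lambda(\phi)$.
\end{theorem}

Both results rest on a realisation theorem. A \emph{directed algebra} with $m$ vertices is a finite-dimensional $\bQ$-algebra $A$ with orthogonal idempotents $e_1+\dots+e_m=1$, such that $e_iAe_i=\bQ e_i$, and $e_jAe_i=0$ for $j<i$. Write $A\oplus A^\vee[-n]$ for its trivial extension by the dual bimodule, placed in degree $n$.

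\begin{theorem}\label{thm:realise}
Let $A$ be a directed algebra with $m$ vertices. For all sufficiently large $n$, there is a simply connected Stein domain of complex dimension $n$, containing graded Lagrangian spheres $V_1,\dots,V_m$, with an isomorphism of graded algebras
\[
\textstyle\bigoplus_{i,j}HF^*(V_i,V_j)\cong (A\oplus A^\vee[-n])\otimes\bC
\]
taking the unit of $V_i$ to $e_i$.
\end{theorem}

For $n\geq 3m$, the growth rates above depend only on $A$. They are therefore specified by a finite table of rational numbers.

\begin{corollary}\label{cor:undecidable}
There is no algorithm which, given a directed algebra with thirteen vertices, decides whether the growth rate of the associated symplectomorphism $\tau_{13}^{-1}\tau_1\cdots\tau_{12}$ is algebraic.
\end{corollary}

The same algebras occur in algebraic geometry. Let $h$ denote the categorical entropy of \cite{DHKK}, at parameter zero.

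\begin{theorem}\label{thm:mirror}
There is a smooth complex projective variety $Z$, and an autoequivalence $\Psi$ of $D^b(Z)$, such that $e^{h(\Psi)}$ is the transcendental number of Theorem \ref{thm:main}. Theorem \ref{thm:universal} and Corollary \ref{cor:undecidable} also hold for spherical twists on smooth projective varieties, with $\Ext^*$ in place of $HF^*$.
\end{theorem}

\subsection{Context}

On a surface, Nielsen--Thurston theory shows that intersection numbers grow either at most linearly, or exponentially at the rate of a pseudo-Anosov dilatation, which is an algebraic unit \cite{FLP}. Keating and Smith \cite{KS} carried this dichotomy over to the conifold smoothing, by localising Floer theory to a surface, and used it to classify spherical objects. They point out the resulting algebraicity of growth rates, and its relation to categorical entropy. It is natural to ask how much of this structure belongs to symplectic mapping class groups in general.

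Dimitrov, Haiden, Katzarkov and Kontsevich raised the question of algebraicity for entropies of smooth and proper categories \cite[Section 4]{DHKK}. Algebraic values have been found for automorphisms of projective varieties \cite{KT}, for a spherical twist composed with a line bundle \cite{Fan}, for products of two spherical twists \cite{BK}, and for products of Penner type on plumbings along trees \cite{BCJKL}. See \cite{Lee} for recent work comparing Floer-theoretic and categorical entropies. We know of no earlier transcendental example, in either the symplectic or the categorical setting.

There are two precedents elsewhere. Bell, Diller and Jonsson \cite{BDJ} found a rational map with transcendental dynamical degree, and Anick \cite{Anick} encoded Diophantine problems in the Poincar\'e series of loop spaces. Theorem \ref{thm:realise} is a symplectic counterpart of Orlov's realisation of directed algebras on projective varieties \cite{Orlov}.

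Our examples have large dimension. We do not decide whether transcendental growth occurs in complex dimension two or three, and we do not treat closed manifolds or fixed point Floer cohomology.

\subsection{Remarks on the proofs}

Divide the spheres into two groups, and twist positively in the first and negatively in the second, as in Penner's construction \cite{Penner}. On a surface, the resulting mapping class acts on weights by a non-negative integer matrix. Proposition \ref{prop:penner} shows that here it acts by a matrix of functors, again with no cancellation. For Theorem \ref{thm:main}, those functors move points of $\bP^1$ by a random walk on $\bZ^2$. The growth rate is then read off from the bound state created by a single impurity in the square lattice, a classical problem whose answer is an elliptic integral. For Theorem \ref{thm:universal}, the functors count the periodic orbits of a machine with two stacks. In both this argument and those of \cite{Fan,BDJ}, the growth rate solves a renewal equation.

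To prove Theorem \ref{thm:realise}, we realise $A$ by constant sheaves on smooth balls, convert the balls into Lagrangian discs using Nadler--Zaslow \cite{NZ}, and cap off the discs. The idea of encoding complexes by Lagrangian discs goes back to Abouzaid--Seidel \cite{AS-recomb} and Lazarev--Sylvan \cite{LS}. Trivial extensions appear as Floer algebras of spheres in \cite{Seidel-susp}.

\section{Twists in trivial extensions}\label{sec:twists}

Modules are right modules, and functors are derived. The dimension of a complex is the total dimension of its cohomology. We extend scalars from $\bQ$ to $\bC$ without comment. A directed algebra $A$ has finite global dimension, so its bounded derived category $D(A)$ of finite-dimensional modules has the Serre functor $\sS=-\otimes_AA^\vee$.

\subsection{Configurations}

Let $\cC$ be a $\bC$-linear triangulated category with an $A_\infty$-enhancement, in which all spaces $\Hom^*(L,L')$ are finite-dimensional. Fix a directed algebra $A$ with $m$ vertices and an integer $n\geq3m$, and put $B=A\oplus A^\vee[-n]$.

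\begin{definition}
An \emph{$A$-configuration} in $\cC$ is a sequence of $n$-spherical objects $V_1,\dots,V_m$, with an isomorphism of graded algebras $\bigoplus\Hom^*(V_i,V_j)\cong B$ taking the identity of $V_i$ to $e_i$.
\end{definition}

The twist $T_i$ in $V_i$ is an autoequivalence \cite{ST}, and there are exact triangles
\begin{equation}\label{eq:twist}
\Hom^*(V_i,L)\otimes V_i\to L\to T_iL,\qquad T_i^{-1}L\to L\to\Hom^*(L,V_i)^\vee\otimes V_i.
\end{equation}

\begin{lemma}\label{lem:formal}
The triangulated subcategory generated by an $A$-configuration is equivalent to the homotopy category $\Tw B$ of twisted complexes over the graded algebra $B$, with $V_i$ corresponding to $e_iB$.
\end{lemma}

\begin{proof}
Take a minimal, strictly unital $A_\infty$-model on $B$. Consider $s\geq3$ composable homogeneous morphisms, none a multiple of an identity, of which $j$ have degree $n$. Those of degree zero strictly increase the index of the vertex, so at most $m-1$ of them are consecutive. Hence $s<(j+1)m$. Their product $\mu^s$ has degree $jn+2-s$. If it is non-zero then this degree is $0$ or $n$, which gives $s-2\geq n\max(1,j-1)\geq(j+1)m$, a contradiction. So $\mu^s=0$ for $s\geq3$.
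\end{proof}

\subsection{Growth rates}

Fix $0<r<m$, and put
\[
\epsilon_0=e_1+\dots+e_r,\quad \epsilon_1=1-\epsilon_0,\quad A_0=\epsilon_0A\epsilon_0,\quad A_1=\epsilon_1A\epsilon_1,\quad X=\epsilon_1A\epsilon_0 .
\]
We study the autoequivalence
\[
\Psi=\Psi_1\Psi_0,\qquad \Psi_0=T_1\cdots T_r,\qquad \Psi_1=T_m^{-1}\cdots T_{r+1}^{-1}.
\]
Let $\lambda(\Psi)$ be the supremum of $\limsup_k(\dim\Hom^*(L,\Psi^kL'))^{1/k}$ over all $L,L'\in\cC$.

Both $A_0$ and $A_1$ are quotients of $B$. For $L\in\Tw B$, define
\[
\mu_0L=L\otimes_BA_0\in D(A_0),\qquad \mu_1L=L\otimes_BA_1\in D(A_1),\qquad |L|=\dim\mu_0L+\dim\mu_1L.
\]

\begin{lemma}\label{lem:growth}
We have $\lambda(\Psi)=\max_j\limsup_k|\Psi^kV_j|^{1/k}$. The supremum defining $\lambda(\Psi)$ is attained by some pair $(V_i,V_j)$.
\end{lemma}

\begin{proof}
Every $L\in\Tw B$ is isomorphic to a minimal twisted complex, whose differential has entries in the radical of $B$. This has $\nu(L)=\dim L\otimes_B(B/\mathrm{rad}\,B)$ terms. Since $A_0$ and $A_1$ have finite global dimension, $\nu(L)$ and $|L|$ agree up to a bounded factor.

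Let $L,L'\in\cC$. By \eqref{eq:twist}, there are maps $L'\to\Psi_0L'\leftarrow\Psi L'$ whose cones lie in $\Tw B$. Apply $\Psi^k$ to these. We get
\[
\dim\Hom^*(L,\Psi^{k+1}L')\leq\dim\Hom^*(L,\Psi^kL')+C\sum_j\nu(\Psi^kV_j),
\]
with $C$ independent of $k$. This bounds $\lambda(\Psi)$ from above.

For the converse, put $\sigma(L)=\sum_i\dim\Hom^*(V_i,L)$. By \eqref{eq:twist} and duality,
\[
\nu(T_i^{\pm1}L)\leq\nu(L)+\sigma(L),\qquad \sigma(T_i^{\pm1}L)\leq C\sigma(L).
\]
Hence $\nu(\Psi^kV_j)\leq1+C'\sum_{l<k}\sigma(\Psi^lV_j)$. So for some $i$, the dimension of $\Hom^*(V_i,\Psi^kV_j)$ has at least the exponential growth rate of $\nu(\Psi^kV_j)$.
\end{proof}

\subsection{Products of Penner type}

Let $\cP\subset\Tw B$ consist of the objects $L$ which fit into an exact triangle $L_1\to L\to L_0$, where $L_0$ is a twisted complex on $V_1,\dots,V_r$ and $L_1$ is one on $V_{r+1},\dots,V_m$. It contains every $V_j$. Let
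\[
\Phi=-\otimes_{A_1}X\colon D(A_1)\to D(A_0),
\]
and let $\Phi^L$ be its left adjoint.

\begin{proposition}\label{prop:penner}
The functors $\Psi_0$ and $\Psi_1$ preserve $\cP$. For $L\in\cP$, they act on the pair $(Y,U)=(\mu_0L,\mu_1L)$ by
\begin{align*}
\Psi_0&\colon (Y,U)\mapsto\big(\sS Y[1-n]\oplus\Phi U[1],\ U\big),\\
\Psi_1&\colon (Y,U)\mapsto\big(Y,\ \sS^{-1}U[n-1]\oplus\Phi^LY[-1]\big).
\end{align*}
\end{proposition}

\begin{proof}
Expand $T_1\cdots T_rL$ using \eqref{eq:twist}. The result consists of $L$, together with a term
\[
Le_{i_s}\otimes e_{i_s}Ae_{i_{s-1}}\otimes\dots\otimes e_{i_2}Ae_{i_1}\otimes e_{i_1}B\,[s]
\]
for each sequence $i_1<\dots<i_s\leq r$. These terms form the reduced bar complex over $A_0$, so
\begin{equation}\label{eq:block}
\Psi_0L\cong\Cone\big(L\epsilon_0\otimes_{A_0}\epsilon_0B\to L\big).
\end{equation}
The first term is a twisted complex on $V_1,\dots,V_r$. Hence $\mu_1\Psi_0L=\mu_1L$, and the octahedral axiom applied to $L_1\to L\to\Psi_0L$ shows that $\Psi_0L\in\cP$.

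Applying $\mu_0$ to the arrow in \eqref{eq:block} gives the map $L\otimes_BB\epsilon_0\to L\otimes_BA_0$ induced by the surjection $B\epsilon_0\to A_0$. Thus $\mu_0\Psi_0L=L\otimes_BI[1]$, where
\[
I=\ker(B\epsilon_0\to A_0)=A_0^\vee[-n]\oplus X.
\]
This is a splitting of right $A_0$-modules. It is also preserved by left multiplication by the subalgebra
\[
B'=\epsilon_0B\epsilon_0\oplus\epsilon_1B\epsilon_1\oplus X,
\]
because $\epsilon_1B\epsilon_0=X$ has no part in degree $n$. Moreover, $B'$ acts on the two summands through its quotients $A_0$ and $A_1$ respectively.

Since $L\in\cP$, we can write $L$ as the cone of a map $L_0[-1]\to L_1$. This is a twisted complex whose differential has all its entries in $B'$. Therefore
\[
L\otimes_BI=\big(Y\otimes_{A_0}A_0^\vee[-n]\big)\oplus\big(U\otimes_{A_1}X\big),
\]
which is the first formula.

For the second, use the duality $L\mapsto L^*=\Hom_B(L,B)$. The algebra $B^{\mathrm{op}}$ is the trivial extension of $A^{\mathrm{op}}$, which is directed for the reverse order, with $A_1^{\mathrm{op}}$ as its first block. The duality exchanges the two triangles in \eqref{eq:twist} and matches the two classes $\cP$. So it turns $\Psi_1$ into the functor $\Psi_0$ for $B^{\mathrm{op}}$. It also takes $Y$ and $U$ to their duals over $A_0$ and $A_1$. The case already proved shows that $\Psi_1$ preserves $\cP$ and $\mu_0$, and that
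\[
(\mu_1\Psi_1L)^*=\big(A_1^\vee\otimes_{A_1}U^*\big)[1-n]\oplus\big(X\otimes_{A_0}Y^*\big)[1].
\]
The duals of $A_1^\vee\otimes_{A_1}U^*$ and $X\otimes_{A_0}Y^*$ over $A_1$ are $\sS^{-1}U$ and $\Phi^LY$.
\end{proof}

\section{Lagrangian spheres with prescribed Floer algebra}

\subsection{Sheaves on finite posets}

Give a finite poset $N$ the topology whose open sets are the upper sets. A sheaf is then a covariant functor on $N$. We write $|N|$ for the nerve, which is weakly equivalent to $N$ \cite{McCord}. For an open subset $U$, let $\bQ_U$ be the extension by zero of the constant sheaf. Then
\begin{equation}\label{eq:ext}
\Ext^*(\bQ_U,\bQ_{U'})=H^*(U,U\setminus U').
\end{equation}
The same formula holds for semi-algebraic open subsets of $\bR^n$.

\begin{lemma}\label{lem:cells}
Let $F$ be a bounded complex of sheaves of finite-dimensional $\bQ$-vector spaces on $N$. There are a finite poset $E$, an order-preserving map $\pi\colon E\to N$ and an integer $l$ such that
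\[
\Cone(\bQ_N\to\pi_*\bQ_E)\cong F[-l].
\]
\end{lemma}

\begin{proof}
Write $E_y=\pi^{-1}(N_{\geq y})$. The cone in the statement is dual to the contravariant functor $y\mapsto\widetilde C_*(E_y)$ of reduced rational chains on the nerves. So we must realise a shift of the stalkwise dual of $F$ in this form.

Replace that dual by a bounded complex $C$ of projective functors. Each generator is located at some $x\in N$, and contributes a copy of $\bQ$ at every $y\leq x$. After a shift, the generators have homological degrees in $[d,2d]$ for some $d\geq2$.

Start from $E=N$, for which every $E_y$ is contractible, and add the generators in order of degree. At each stage we keep a quasi-isomorphism $\theta$ from the part of $C$ already treated to $\widetilde C_*(E_\bullet)$. Each $E_y$ will be obtained from a contractible space by attaching cells of dimension at least $d$, so it will be $(d-1)$-connected.

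Let $\gamma$ be the next generator, of degree $j$ and located at $x$. The cycle $\theta(\partial\gamma)$ defines a class in $H_{j-1}(E_x;\bQ)$. As $j-1\leq2d-1$, the rational Hurewicz theorem shows that a non-zero multiple of this class is spherical. By simplicial approximation, that multiple is represented by an order-preserving map $f\colon\Sigma\to E_x$, where $\Sigma$ is the face poset of a triangulated $(j-1)$-sphere.

Enlarge $E$ to $E\sqcup\Sigma\sqcup\{c\}$. For $\sigma\in\Sigma$ and $e\in E$, declare that $\sigma<c$, and that $\sigma<e$ if $f(\sigma)\leq e$. Send all the new elements to $x$. Up to homotopy, this attaches a $j$-cell along $f$ to $E_y$ when $y\leq x$, and it leaves the other $E_y$ unchanged. The new cell, rescaled and corrected by a chain in $E_x$, defines $\theta(\gamma)$. The extended map $\theta$ is a quasi-isomorphism by the five lemma.
\end{proof}

\begin{proposition}\label{prop:poset}
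Let $A$ be a directed algebra with $m$ vertices. There are a finite poset $N$ with a minimum $*$, contractible open subsets $U_1,\dots,U_m$ not containing $*$, and integers $d_i$, such that the objects $\bQ_{U_i}[d_i]$ form a strong exceptional collection with endomorphism algebra $A$.
\end{proposition}

\begin{proof}
We induct on $m$, starting from a point when $m=0$. Suppose that $G_i=\bQ_{U_i}[d_i]$, for $i<m$, realise the algebra $A'$ on the first $m-1$ vertices. Their triangulated hull is equivalent to $D(A')$. So it contains an object $F$ for which $\bigoplus_i\Ext^*(G_i,F)$ is the $A'$-module $e_mA(1-e_m)$, in degree zero. Apply Lemma \ref{lem:cells} to $F$.

Let $N'=E\sqcup N$, where $e<x$ if $\pi(e)\leq x$. Let $p\colon N'\to N$ be the retraction which extends $\pi$. Since $z\leq p(z)$ for all $z\in N'$, the map $p^{-1}(Z)\to Z$ is a homotopy equivalence for every subposet $Z\subset N$. Put
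\[
U_i'=p^{-1}(U_i)\quad(i<m),\qquad U_m'=N.
\]
These are contractible open subsets of $N'$. By \eqref{eq:ext}, $p^*$ is fully faithful on the $G_i$. Also
\[
\Ext^*(\bQ_{U'_m},\bQ_{U'_i})=H^*(N,N\setminus U_i)=0\qquad(i<m),
\]
because both posets on the right have a minimum.

Pushing forward the sequence $0\to\bQ_{U_m'}\to\bQ_{N'}\to\bQ_E\to0$ gives $p_*\bQ_{U'_m}\cong F[-l-1]$. By adjunction,
\[
\bigoplus_{i<m}\Ext^*\big(p^*G_i,\bQ_{U'_m}[l+1]\big)\cong e_mA(1-e_m)
\]
as $A'$-modules. So the new collection has endomorphism algebra $A$. Finally, adjoin a new minimum to $N'$. This changes none of the $\Ext$ groups, since extension by zero from an open subset is fully faithful.
\end{proof}

\subsection{From posets to balls}

\begin{lemma}\label{lem:balls}
Take $N$ and $U_i$ as in Proposition \ref{prop:poset}. For all large $n$, there are open sets $\Omega_1,\dots,\Omega_m\subset\bR^n$ whose closures are smooth balls with pairwise transverse real analytic boundaries, and isomorphisms
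\[
\Ext^*(\bQ_{U_i},\bQ_{U_j})\cong\Ext^*(\bQ_{\Omega_i},\bQ_{\Omega_j})\qquad(i\leq j)
\]
compatible with composition.
\end{lemma}

\begin{proof}
For large $n\geq6$, realise the nerve of $N\setminus\{*\}$ as a full subcomplex, of codimension at least three, of a linear triangulation of $\bR^n$. Label all the other vertices by $*$. The labels on any simplex then form a chain in $N$. Let $\chi_i$ be the simplexwise linear function equal to $1$ on the vertices in $U_i$ and to $0$ on the others. Put $\Omega_i(a)=\{\chi_i>a\}$.

Suppose that $1>a\geq b>0$. On $\Omega_i(a)$, the vertices in $U_i$ have positive total barycentric weight. On $\Omega_i(a)\setminus\Omega_j(b)$ the same holds for $U_i\setminus U_j$, since $\chi_i>\chi_j$ there. Moving all the weight linearly onto these vertices gives deformation retractions
\begin{equation}\label{eq:retract}
\Omega_i(a)\to|U_i|,\qquad \Omega_i(a)\setminus\Omega_j(b)\to|U_i\setminus U_j|.
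\end{equation}

For $x\in\bR^n$, let $q(x)$ be the largest label $y$ such that the vertices with label at least $y$ have weight greater than $1/2$ at $x$. The map $q\colon\bR^n\to N$ is continuous, and $q^{-1}(U_i)=\Omega_i(1/2)$. On the nerve of any subposet of $N\setminus\{*\}$, it is pointwise comparable, hence homotopic, to the weak equivalence of \cite{McCord}. By \eqref{eq:ext} and \eqref{eq:retract}, $q^*$ is therefore fully faithful on the $\bQ_{U_i}$.

Choose $1/2>c_1>\dots>c_m>0$, and let $\iota_i\colon\bQ_{\Omega_i(1/2)}\to\bQ_{\Omega_i(c_i)}$ be the natural map. For $i\leq j$, \eqref{eq:retract} shows that composition with $\iota_j$ and with $\iota_i$ gives isomorphisms
\[
\Ext^*(\bQ_{\Omega_i(1/2)},\bQ_{\Omega_j(1/2)})\to\Ext^*(\bQ_{\Omega_i(1/2)},\bQ_{\Omega_j(c_j)})\leftarrow\Ext^*(\bQ_{\Omega_i(c_i)},\bQ_{\Omega_j(c_j)}).
\]
These match $\alpha$ with $\alpha'$ when $\iota_j\alpha=\alpha'\iota_i$, a relation which is compatible with composition. It remains to smooth the sets $\Omega_i(c_i)$.

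Work in a cube containing the supports of the $\chi_i$ in its interior. Let $x$ lie in the interior of a simplex $\sigma$, and put $J=\{j:\chi_j(x)=c_j\}$. The sets of vertices of $\sigma$ lying in $U_j$, for $j\in J$, are nested. They are distinct, non-empty and proper, since the $c_j$ are distinct and lie in $(0,1)$. So there are vectors $v_i$ parallel to $\sigma$ with $\partial_{v_i}\chi_j=\delta_{ij}$ for $i,j\in J$. These equations hold throughout the open star of $\sigma$.

Let $f_j$ be a polynomial which is $C^1$-close on the cube to a fine mollification of $\chi_j$, and put $\chi_j^s=(1-s)\chi_j+sf_j$. Near $x$, the matrix $(\partial_{v_i}\chi^s_j)_{i,j\in J}$ is close to the identity, and $\chi^s_j\neq c_j$ for $j\notin J$. By compactness, one choice of the $f_j$ works for a finite cover by such neighbourhoods. On each of them, solve
\[
\partial_s\chi_j^s+\partial_w\chi_j^s=0\qquad(j\in J)
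\]
for $w$ in the span of the $v_i$. A partition of unity gives a time-dependent Lipschitz vector field, tangent to every simplex, which solves the $j$th equation near $\{\chi^s_j=c_j\}$. Its flow carries all the $\Omega_j(c_j)$ simultaneously to the subsets $\Omega_j=\{f_j>c_j\}$ of the cube. These have smooth and mutually transverse boundaries.

Finally, $\overline\Omega_j$ is homeomorphic to a regular neighbourhood of the contractible complex $|U_j|$. Its boundary is simply connected, since that complex has codimension at least three. By the $h$-cobordism theorem, it is a ball.
\end{proof}

\subsection{From balls to spheres}

Let $j\colon\Omega\to S^n$ be the inclusion of an open set with real analytic boundary, and let $\rho$ be a defining function which is positive on $\Omega$. The \emph{standard brane} $L_\Omega\subset T^*S^n$ is the graph of $d\log\rho$ over $\Omega$. We use the following case of the main theorem of \cite{NZ}.

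\begin{theorem}[Nadler--Zaslow]\label{thm:NZ}
There are isomorphisms $HF^*(L_\Omega,L_{\Omega'})\cong\Ext^*(j_*\bC_\Omega,j'_*\bC_{\Omega'})$ which take the triangle product to composition.
\end{theorem}

The brane $L_\Omega$ is asymptotic to a conormal lift of $\partial\Omega$, and a small Hamiltonian isotopy near infinity makes it conical. For sets with transverse boundaries, these Legendrian lifts are disjoint. In that case the Floer groups and their products need no perturbation at infinity, and they are unchanged by the isotopy.

\begin{proof}[Proof of Theorem \ref{thm:realise}]
Apply Proposition \ref{prop:poset} and Lemma \ref{lem:balls} to $A^{\mathrm{op}}$, with its vertices in reverse order, and view the resulting balls in $S^n$. Verdier duality is contravariant, and exchanges $\bC_\Omega$ and $j_*\bC_\Omega$ up to shift. So after renumbering and shifting gradings, Theorem \ref{thm:NZ} gives conical Lagrangian discs $L_1,\dots,L_m$ with disjoint ends, such that $HF^*(L_i,L_j)=e_jAe_i$ for $i<j$. These groups lie in degree zero, and the products are those of $A$.

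Take a large disc bundle in $T^*S^n$, and attach a Weinstein handle along the boundary of each $L_i$, parametrised as the boundary of a disc. The result $M$ is a Weinstein domain, and so is Stein up to deformation \cite{CE}. It is homotopy equivalent to a wedge of $n$-spheres, so it is simply connected and has $c_1=0$. Each $L_i$ closes up to a Lagrangian $V_i$ diffeomorphic to $S^n$.

Outside the disc bundle, the $V_i$ are disjoint and the Liouville form vanishes on them. The integrated maximum principle \cite[Lemma 7.2]{AS-viterbo} therefore confines holomorphic strips and triangles to the disc bundle. Thus $HF^*(V_i,V_j)=e_jAe_i$ for $i<j$, with the same products. We also have $HF^*(V_i,V_i)=H^*(S^n)$. Poincar\'e duality \cite[Section 12]{Seidel-book} shows that the remaining groups lie in degree $n$, and identifies the whole degree $n$ part with the dual bimodule of the degree zero part.
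\end{proof}

For $n\geq3m$, these spheres form an $A$-configuration in the derived Fukaya category of closed branes in $M$. In that category, $\tau_i(L)\cong T_i(L)$ for every brane $L$ \cite[Section 17]{Seidel-book}. By Lemma \ref{lem:growth}, it follows that
\begin{equation}\label{eq:geometric}
\lambda(\tau_m^{-1}\cdots\tau_{r+1}^{-1}\tau_1\cdots\tau_r)=\lambda(\Psi).
\end{equation}

\subsection{Projective varieties}

\begin{lemma}\label{lem:variety}
For every directed algebra $A$, there is a smooth complex projective variety $Z$ with an $A$-configuration in $D^b(Z)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.8]{Orlov}, $D(A)$ embeds fully faithfully in $D^b(Y)$ for some smooth projective $Y$. Let $E_1,\dots,E_m$ be the images of the indecomposable projective modules. After multiplying $Y$ by a projective space, we can assume that $n=\dim Y+1\geq3m$.

Let $Z$ be the projective completion of the total space of $K_Y$, with zero section $\iota$, and put $V_i=\iota_*E_i$. The triangle $E_i\otimes K_Y^{-1}[1]\to\iota^*\iota_*E_i\to E_i$ and Serre duality on $Y$ give
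\[
\Ext^*_Z(V_i,V_j)\cong\Ext_Y^*(E_i,E_j)\oplus\Ext_Y^*(E_j,E_i)^\vee[-n],
\]
where the connecting maps vanish for degree reasons. So the degree zero part is $A$. Since $K_Z$ is trivial near $Y$, the $V_i$ are spherical, and Serre duality on $Z$ identifies the degree $n$ part with the bimodule $A^\vee$.
\end{proof}

By \cite[Theorem 2.6]{DHKK}, $e^{h(\Psi)}=\lim_k(\dim\Ext^*(G,\Psi^kG))^{1/k}$ for any split generator $G$ of $D^b(Z)$. This is the number $\lambda(\Psi)$. The remaining sections are calculations for arbitrary $A$-configurations, so together with Lemma \ref{lem:variety} they also prove Theorem \ref{thm:mirror}.

\section{Proof of Theorem \ref{thm:main}}

Let $\cT=\cO\oplus\cO(1)$ on $\bP^1$, and let $K=\End(\cT)$ be the Kronecker algebra, so that $D(K)\simeq D^b(\bP^1)$. Write $g_a$ for the automorphism $z\mapsto az$, and $\iota$ for the inclusion of the point $z=1$. Consider the Fourier--Mukai functor
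\[
\Phi=(g_2)_*\oplus(g_{1/2})_*\oplus(g_3)_*\oplus(g_{1/3})_*\oplus\iota_*\iota^*.
\]
The complex $X=\Hom^*(\cT,\Phi\cT)$ is concentrated in degree zero. So it is a $K$-bimodule, and $\Phi=-\otimes_KX$. Let $A$ be the directed algebra with four vertices defined by $A_0=A_1=K$ and this $X$. It has dimension $28$.

The left adjoint $\Phi^L$ has the same five summands as $\Phi$, except that the last is shifted by $[-1]$. The Serre functor is $\otimes\,\cO(-2)[1]$. We also have
\[
\iota_*\iota^*\cO(j)=\cO_1,\qquad \iota_*\iota^*\cO_1=\cO_1\oplus\cO_1[1],\qquad \iota_*\iota^*\cO_z=0\quad(z\neq1),
\]
where $\cO_z$ is the skyscraper sheaf at $z$.

Fix $j\in\{1,\dots,4\}$, and put $Y_k=\mu_0\Psi^kV_j$ and $U_k=\mu_1\Psi^kV_j$. One of $Y_0,U_0$ is $\cO$ or $\cO(1)$, and the other is zero. By Proposition \ref{prop:penner}, $Y_k$ and $U_k$ are direct sums of shifts of line bundles of degree $O(k)$, and of shifts of skyscraper sheaves at points $2^a3^b$ with $|a|+|b|\leq2k$.

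Let $b_k,b_k'$ be the numbers of line bundles in $Y_k,U_k$. Let $y_k,u_k\in\ell^2(\bZ^2)$ record the multiplicities of the skyscraper sheaves. Write $\delta$ for the unit vector at the origin, $H$ for the adjacency operator of the square lattice, and $H'=H+2\langle\delta,\cdot\rangle\delta$. Proposition \ref{prop:penner} gives
\begin{align*}
b_{k+1}&=b_k+4b_k', & y_{k+1}&=y_k+H'u_k+b'_k\delta,\\
b'_{k+1}&=b'_k+4b_{k+1}, & u_{k+1}&=u_k+H'y_{k+1}+b_{k+1}\delta.
\end{align*}
Put
\[
\Theta(s)=\begin{pmatrix}1&s\\ s&1+s^2\end{pmatrix}.
\]
This matrix is positive definite, and its larger eigenvalue $\kappa(s)$ satisfies $\kappa^{1/2}-\kappa^{-1/2}=|s|$. The pair $(b_k,b_k')$ evolves by $\Theta(4)$. Consequently
\begin{equation}\label{eq:walk}
(y_{k+1},u_{k+1})=\Theta(H')(y_k,u_k)+\xi_k,
\end{equation}
where $\xi_k$ has non-negative entries and norm $O(\kappa(4)^k)$.

\begin{lemma}\label{lem:bound-state}
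The norm of $H'$ is the unique $\eta>4$ with $\AGM(\eta+4,\eta-4)=2$. It is an eigenvalue, with an eigenvector which is not orthogonal to $\delta$.
\end{lemma}

\begin{proof}
The spectrum of $H$ is $[-4,4]$, and $H'$ is a positive rank one perturbation of $H$. So the rest of the spectrum of $H'$ consists of the eigenvalues $\eta>4$ satisfying $2\langle\delta,(\eta-H)^{-1}\delta\rangle=1$, with eigenvectors $(\eta-H)^{-1}\delta$. There are $\binom{2l}{l}^2$ closed walks of length $2l$ in $\bZ^2$. By Gauss's formula \cite[Chapter 1]{BB},
\[
\langle\delta,(\eta-H)^{-1}\delta\rangle=\sum_{l\geq0}\binom{2l}{l}^2\eta^{-2l-1}=\frac{1}{\AGM(\eta+4,\eta-4)}.
\]
The denominator increases from $0$ to $\infty$ as $\eta$ runs over $(4,\infty)$.
\end{proof}

It follows that $\Theta(H')$ is a positive operator of norm $\kappa(\eta)>\kappa(4)$. By \eqref{eq:walk}, the norm of $(y_k,u_k)$ is $O(\kappa(\eta)^k)$. These vectors have support of size $O(k^2)$, so $|\Psi^kV_j|=O(k\,\kappa(\eta)^k)$ for every $j$.

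For $j=4$ we have $y_1=\delta$. All the terms in \eqref{eq:walk} have non-negative entries, so
\[
\langle\delta,y_{k+1}\rangle\geq\big\langle(\delta,0),\Theta(H')^k(\delta,0)\big\rangle\geq c\,\kappa(\eta)^k
\]
for some $c>0$, by Lemma \ref{lem:bound-state}. Lemma \ref{lem:growth} now gives $\lambda(\Psi)=\kappa(\eta)$.

Suppose that this number were algebraic. Then so would be $\eta$. Now
\[
\frac{1}{\AGM(\eta+4,\eta-4)}=\frac{2}{\pi\eta}\,\mathbf K(4/\eta),
\]
where $\mathbf K$ is the complete elliptic integral of the first kind. Schneider \cite{Schneider} proved that $\omega/\pi$ is transcendental for any non-zero period $\omega$ of an elliptic curve with algebraic invariants. So the right-hand side would be transcendental, whereas it equals $1/2$. Theorem \ref{thm:realise} and \eqref{eq:geometric} complete the proof. \qed

\section{Encoding computations}

Throughout this section, $\cS$ is decidable in linear space. We take $A_1=\bQ$, so that $X$ is simply an $A_0$-module. Proposition \ref{prop:penner} will reduce everything to the numbers
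\[
w_k=\dim\Hom^*(X,\sS^{-k}X).
\]
We choose $A_0$ and $X$ so that these can be computed exactly, and record $\cS$.

\subsection{Two Calabi--Yau algebras}

Let $R$ be a connected graded algebra which is Koszul and Calabi--Yau of dimension $\ell$. Its Beilinson algebra $\nabla R=\End\big(\bigoplus_{0\leq i<\ell}R(-i)\big)$ is directed, with $\ell$ vertices. Restriction to the degrees $0,\dots,\ell-1$ identifies bounded complexes built from these $R(-i)$ with objects of $D(\nabla R)$.

Minamoto and Mori \cite[Section 4]{MM} show that for $k\geq0$, the bimodule representing $\sS^{-k}$ is, up to shift, the matrix $(R_{\ell k+j-i})_{i,j}$. (In general it is twisted by the Nakayama automorphism, which is trivial here.) For two such complexes $Y,Y'$, it follows that
\begin{equation}\label{eq:MM}
\dim\Hom^*_{\nabla R}(Y,\sS^{-k}Y')=\dim\Ext^*_R(Y,Y')_{\ell k},
\end{equation}
where the subscript is the internal degree.

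We apply this to two algebras. For $g\geq2$, let
\[
\Pi=\bQ\langle x_1,y_1,\dots,x_g,y_g\rangle\big/\big(\textstyle\sum_i[x_i,y_i]\big),\qquad
\Lambda=\bQ\langle x,y,z\rangle/(xy-2yx,\ yz-2zy,\ zx-2xz).
\]
These are Koszul and Calabi--Yau, of dimensions two and three; see for instance \cite{Bocklandt}. From now on $R=\Pi\otimes\Pi$, with its total grading, which is Koszul and Calabi--Yau of dimension four.

The words not containing $y_gx_g$ form a basis of $\Pi$; call them \emph{reduced}. For $i<g$, multiplication by $x_i$ on either side takes reduced words to reduced words. The numbers $r_k=\dim R_k$ have generating series $(1-2gt+t^2)^{-2}$. If $\omega=g+\sqrt{g^2-1}$, then $\omega^k\leq r_k=O(k\omega^k)$.

\subsection{A machine with two stacks}

Call $x_2,\dots,x_{g-1}$, in the first and second factors of $R$, the \emph{left} and \emph{right letters}. A \emph{machine} has a finite set of states, each of which reads either the left or the right side. It has a set of instructions $(q,a;q',b)$, where $q,q'$ are states, $a$ is a letter on the side read by $q$, and $b$ is a letter on either side. There is at most one instruction for each pair $(q,a)$.

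A \emph{configuration} of size $k$ is a pair $(q,w)$, where $w=u\otimes v\in R_k$ is a pair of reduced words. We view $u$ and $v$ as stacks with their first letters on top. The instruction $(q,a;q',b)$ takes $(q,aw)$ to $(q',bw)$. This defines a partial self-map of the set of configurations of each size.

\begin{lemma}\label{lem:machine}
For some $g$, there is a machine with exactly $\sum_{s\in\cS}r_{k-4s}$ periodic orbits of size $k$, for every $k$. It can be constructed effectively from a linear space algorithm for $\cS$.
\end{lemma}

\begin{proof}
By tape compression, there is a deterministic one-tape Turing machine with the following property. Started on a blank tape of $l$ cells, it never leaves the tape, and it accepts if and only if $l=4s-2$ with $s\in\cS$.

Let $\Sigma$ be an alphabet with two tracks. The first holds a tape symbol, possibly marked by a state of the Turing machine. The second holds a digit in a base which is large enough for an $l$-digit counter to exceed the number of configurations on $l$ cells. Define a partial map $\theta$ on $\Sigma^l$ as follows.
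\begin{itemize}
\item If the first track is a configuration which has not halted, and the counter is not full, then perform one step and add one to the counter.
\item If the first track is an accepting configuration, then return the initial configuration, with counter zero.
\end{itemize}
In all other cases $\theta$ is undefined. The counter increases except at a reset, so any periodic orbit contains the initial word. Hence $\theta$ has one periodic orbit on $\Sigma^l$ if $l=4s-2$ with $s\in\cS$, and none otherwise.

A finite automaton can compute $\theta$ in one sweep to the right followed by one sweep to the left. The first sweep determines which case applies, and records in each cell the content of its left neighbour. The second sweep rewrites the word.

We implement these sweeps with two stacks and end markers $\vdash,\dashv$. A right-moving state pops a letter from the right stack and pushes one on the left stack. On reading $\dashv$, it puts that marker back and becomes left-moving. Left-moving states behave symmetrically, and on reading $\vdash$ they enter a fixed right-moving state $q_0$. Markers are pushed at no other time. There is no instruction for an unexpected letter, or for a case in which $\theta$ is undefined. For large $g$, there are enough letters to do this.

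Each step of a sweep shortens the stack being read. So a periodic orbit must turn at both markers. Just after a turn at $\vdash$, it is in a configuration
\[
\big(q_0,\ {\vdash}u\otimes w{\dashv}v\big),\qquad w\in\Sigma^l.
\]
One round trip replaces $w$ by $\theta(w)$, and does not read $u$ or $v$. Thus periodic orbits of size $k$ correspond to a periodic orbit of $\theta$ on some $\Sigma^l$, together with an arbitrary basis element $u\otimes v$ of $R_{k-l-2}$.
\end{proof}

Fix this machine, and let $Q$ be its set of states. Let $I$ be the disjoint union of its set of instructions and a copy of $Q$. Define a map of free graded $R$-modules
\[
\partial\colon R(-1)^{I}\to R^{Q}.
\]
The generator of an instruction $(q,a;q',b)$ is sent to $qa-q'b$. The generator indexed by a state $q$ is sent to $qx_1$, with $x_1$ on the side read by $q$.

\begin{lemma}\label{lem:kernel}
The kernel of $\partial$ in degree $k$ has dimension $\sum_{s\in\cS}r_{k-4s}$. The transpose $\partial^*\colon R^Q\to R(1)^I$ is injective.
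\end{lemma}

\begin{proof}
Form the graph of transitions between configurations of size $k$. Add a vertex $\infty$, with an edge to it from each configuration in which the letter read is $x_1$. In degree $k$, the map $\partial$ is the boundary map of this graph relative to $\infty$, so its kernel is the first homology of the graph. Each vertex has at most one outgoing edge. Hence the periodic orbits form a basis of that homology, and Lemma \ref{lem:machine} applies.

The component of $\partial^*$ indexed by $q$ multiplies the $q$th coordinate on the right by $x_1$. This is injective, by the description of reduced words.
\end{proof}

Let $Y\in D(\nabla R)$ be the cone of $\partial$. The kernel of $\partial$ vanishes in degrees at most three, so $Y$ is a module. By \eqref{eq:MM} and Lemma \ref{lem:kernel},
\begin{equation}\label{eq:cross}
\begin{aligned}
\dim\Hom^*(R,\sS^{-k}Y)&=|Q|\,r_{4k}-|I|\,r_{4k-1}+2\sum_{s\in\cS}r_{4k-4s},\\
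\dim\Hom^*(Y,\sS^{-k}R)&=|I|\,r_{4k+1}-|Q|\,r_{4k}.
\end{aligned}
\end{equation}

\subsection{A wandering point}

We have no control over $\Hom^*(Y,\sS^{-k}Y)$. To remove these groups from the calculation, we tensor $Y$ with an object which the Serre functor moves off itself. Let
\[
\fp=\Lambda/\big(z\Lambda+(x-y)\Lambda\big).
\]

\begin{lemma}\label{lem:point}
The module $\fp$ defines an object of $D(\nabla\Lambda)$. For $k\geq1$, the spaces $\Hom^*(\Lambda,\sS^{-k}\fp)$ and $\Hom^*(\fp,\sS^{-k}\Lambda)$ are one-dimensional, and $\Hom^*(\fp,\sS^{-k}\fp)=0$.
\end{lemma}

\begin{proof}
The element $z$ is normal and regular, and $\Lambda/(z)$ is a domain. It follows that $\fp$ has a basis $p_0,p_1,\dots$, with
\[
p_jx=p_{j+1},\qquad p_jy=2^jp_{j+1},\qquad p_jz=0.
\]
Put $v=x/2-2y$, so that $(x-y)z=zv$. There is a resolution
\[
0\to\Lambda(-2)\xrightarrow{\ \binom{-v}{z}\ }\Lambda(-1)^2\xrightarrow{\ (z,\ x-y)\ }\Lambda\to\fp\to0.
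\]
For the same reason, the dual complex resolves the left module $\big(\Lambda/(\Lambda z+\Lambda v)\big)(2)$, which is one-dimensional in every degree $\geq-2$.

In internal degree $j\geq0$, the groups $\Ext^*_\Lambda(\fp,\fp)$ are the cohomology of
\[
\bQ\xrightarrow{\ \binom{0}{1-2^j}\ }\bQ^2\xrightarrow{\ (2^{j+2}-1/2,\ 0)\ }\bQ.
\]
This is exact for $j\geq1$. Now apply \eqref{eq:MM} with $\ell=3$.
\end{proof}

\subsection{Conclusion}

Let
\[
A_0=\nabla R\otimes\nabla\Lambda,\qquad X=(Y\otimes\fp)\oplus(R\otimes\Lambda).
\]
The algebra $A_0$ is directed, with twelve vertices. Its Serre functor is the tensor product of those of the two factors. For $k\geq1$, the K\"unneth formula, \eqref{eq:cross} and Lemma \ref{lem:point} give
\[
w_k=\binom{3k+2}{2}r_{4k}+|I|\,(r_{4k+1}-r_{4k-1})+2\sum_{s\in\cS}r_{4k-4s}.
\]
Put $\rho=\omega^4$ and $v(t)=\sum_kr_{4k}t^k$. Then
\begin{equation}\label{eq:W}
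W(t):=\sum_{k\geq0}w_kt^k=W_0(t)+2v(t)f_\cS(t).
\end{equation}
Here $W_0$ and $v$ lie in $\bQ(t)$, and have non-negative Taylor coefficients. They are regular for $|t|<1/\rho$, and tend to infinity as $t$ increases to $1/\rho$.

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $A$ be the directed algebra with thirteen vertices defined by $A_0$, $A_1=\bQ$ and $X$. Adjoin a fourteenth vertex, with $e_{14}Ae_{13}=\bQ$ and $e_{14}Ae_i=0$ for $i\leq12$. Take a configuration for the enlarged algebra; its first thirteen objects form an $A$-configuration. By Lemma \ref{lem:formal}, a twisted complex $L$ on these thirteen objects satisfies $\Hom^*(L,V_{14})=(\mu_1L)^\vee$.

Write $Y_k=\mu_0\Psi^kV_{13}$, $U_k=\mu_1\Psi^kV_{13}$ and $u_k=\dim U_k$. Thus $Y_0=0$ and $u_0=1$. In this case $\Phi^L=\Hom^*(-,X)^\vee$. Up to shifts of the summands, Proposition \ref{prop:penner} gives
\[
Y_{k+1}=\bigoplus_{j\leq k}U_j\otimes\sS^{k-j}X,\qquad U_{k+1}=U_k\oplus\Hom^*(Y_{k+1},X)^\vee.
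\]
Hence $u_{k+1}=u_k+\sum_{j\leq k}w_{k-j}u_j$, or equivalently
\begin{equation}\label{eq:renewal}
\sum_{k\geq0}\dim\Hom^*(\Psi^kV_{13},V_{14})\,t^k=\sum_{k\geq0}u_kt^k=\frac{1}{1-t-tW(t)}.
\end{equation}
By \eqref{eq:W}, this has the required form, with $a=1-t-tW_0$ and $b=2tv$.

On $[0,1/\rho)$, the denominator in \eqref{eq:renewal} decreases from $1$ to $-\infty$. Let $t_0$ be its zero. Since the $w_k$ are non-negative, there is no zero with $|t|<t_0$. So $t_0$ is the radius of convergence, and $\lambda(\Psi)\geq1/t_0>\rho$.

It remains to bound $|\Psi^kV_j|$ for all $j\leq13$. By \eqref{eq:MM}, $\dim\sS^{-k}A_0$ has exponential growth rate $\rho$. By Serre duality, so does $\dim\sS^kA_0$. Hence $\dim\sS^kY'$ has growth rate at most $\rho$ for every $Y'\in D(A_0)$. The formula for $Y_{k+1}$ then shows that $|\Psi^kV_{13}|$ has growth rate $1/t_0$.

For $j\leq12$, the recursion starts instead from $(e_jA_0,0)$. This adds a summand $\sS^k(e_jA_0)$ to $Y_k$. It also replaces the numerator in \eqref{eq:renewal} by $\sum_{k\geq1}\dim\Hom^*(\sS^k(e_jA_0),X)\,t^k$, which converges for $|t|<1/\rho$. So the growth rate is again at most $1/t_0$. By Lemma \ref{lem:growth}, $\lambda(\Psi)=1/t_0$. Now apply Theorem \ref{thm:realise} and \eqref{eq:geometric}.
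\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undecidable}]
Given a Turing machine, let $\cS$ be the set of powers $2^j$ such that the machine has not halted after $j$ steps. This set is decidable in linear space, uniformly in the machine. So the algebra $A$ of the preceding proof can be computed from the machine. Its growth rate is $1/t_0$, where
\[
a(t_0)=b(t_0)f_\cS(t_0),\qquad 0<t_0<1,
\]
and where $a,b$ are regular at $t_0$ with $b(t_0)>0$.

If the machine halts, then $f_\cS$ is a polynomial. So $t_0$ is a zero of a non-zero element of $\bQ(t)$, and is algebraic.

If it does not halt, then $f_\cS(t)=\sum_{j\geq0}t^{2^j}$. Mahler \cite{Mahler} proved that this function takes transcendental values at all algebraic $t$ with $0<|t|<1$. Since $f_\cS(t_0)=a(t_0)/b(t_0)$, the number $t_0$ is transcendental.

An algorithm deciding algebraicity of the growth rate would therefore solve the halting problem.
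\end{proof}

\end{document}
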